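\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{An $n^{0.271}$ Lower Bound on the Stretch of\\ Linear-Size Additive Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $\epsilon>0$ there are undirected unweighted $n$-vertex graphs on which every $O(n)$-size spanner has additive stretch $+\Omega(n^{73/269-\epsilon})$, where $73/269>0.271$. This improves Huang and Pettie's~\cite{HP} lower bound of $+\Omega(n^{1/11})$, and the subsequent bound of $+\Omega(n^{3/17})$ due to Bodwin, Hoppenworth, Vassilevska Williams, Wein, and Xu~\cite{BHVWX}. The bound persists for spanners with $n^{1+\delta}$ edges, for some $\delta=\delta(\epsilon)>0$. In place of the usual product of an inner and an outer graph, we use a layered graph with edges at many length scales, whose layers become narrower as their edges become longer.
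\end{abstract}

\section{Introduction}

Let $G$ be an undirected unweighted graph on $n$ vertices. A subgraph $H$ is a \emph{spanner} of $G$ with \emph{additive stretch} $+k$ if
\[
\dist_H(u,v)\le \dist_G(u,v)+k
\]
for all vertices $u,v$. We study how small $k$ can be made, in the worst case, when $H$ is limited to $O(n)$ edges.

\paragraph{Upper Bounds.}
Stretch $+6$ is achievable with $O(n^{4/3})$ edges~\cite{BKMP}, whereas polynomially sparser spanners need polynomial stretch~\cite{AB}. At linear size, Pettie~\cite{Pettie} obtained stretch $+\tilde O(n^{9/16})$. Bodwin and Vassilevska Williams~\cite{BV15,BV21} lowered the exponent to $1/2$ and then to $3/7+\epsilon$, and Tan and Zhang~\cite{TZ} lowered it to $0.403$.

\paragraph{Lower Bounds.}
The polynomial lower bounds in Table~\ref{tab:spanner} that precede ours use the \emph{obstacle product} of Abboud and Bodwin~\cite{AB}. One takes an outer graph with many unique shortest paths, built from convex sets of lattice points~\cite{Alon,Hesse,CE}, subdivides its edges, and replaces its vertices by dense inner graphs. Abboud and Bodwin obtained $+\Omega(n^{1/22})$ in this way. Huang and Pettie~\cite{HP} reached $+\Omega(n^{1/11})$ by using a lattice graph as the inner graph too. The exponent was then raised to $2/21$ by Lu, Vassilevska Williams, Wein, and Xu~\cite{LVWX}, to $1/7$ by Bodwin and Hoppenworth~\cite{BH22}, and to $3/17<0.177$ by Bodwin et al.~\cite{BHVWX}.

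We raise the exponent to $73/269-\epsilon$. This is our only result: we do not improve the bounds for emulators or shortcut sets, which are also treated in~\cite{HP}.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
\multicolumn{1}{l}{\bf Citation}&\multicolumn{1}{l}{\bf Spanner Size}&\multicolumn{1}{l}{\bf Additive Stretch}\\\hline\hline
Pettie~\cite{Pettie}&$O(n)$&$\tilde O(n^{9/16})$\\
Bodwin and Vassilevska Williams~\cite{BV15}&$O(n)$&$\tilde O(n^{1/2})$\\
Bodwin and Vassilevska Williams~\cite{BV21}&$O(n)$&$O(n^{3/7+\epsilon})$\\
Tan and Zhang~\cite{TZ}&$O(n)$&$O(n^{0.403})$\\\hline\hline
Abboud and Bodwin~\cite{AB}&$O(n)$&$\Omega(n^{1/22})$\\
Huang and Pettie~\cite{HP}&$O(n)$&$\Omega(n^{1/11})$\\
Lu et al.~\cite{LVWX}&$O(n)$&$\Omega(n^{2/21})$\\
Bodwin and Hoppenworth~\cite{BH22}&$O(n)$&$\Omega(n^{1/7})$\\
Bodwin et al.~\cite{BHVWX}&$O(n)$&$\Omega(n^{3/17})$\\
{\bf new}&$n^{1+\delta(\epsilon)}$&$\Omega(n^{73/269-\epsilon})$\\\hline\hline
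\end{tabular}
\caption{\label{tab:spanner}Sparse additive spanners: upper bounds above, lower bounds below.}
\end{table}

\paragraph{Techniques.}
Subdivided edges make detours expensive, but they add vertices and no density. We therefore want few long edges and many dense ones.

A vertex of our graph is a list of \emph{registers}. Some registers change often, along short edges, and others change rarely, along long edges. Before a long edge, the critical paths return the fast registers to zero, so that few copies of that edge are needed. They do this using exact ties between edge lengths, and so remain shortest paths. Afterwards they reload the fast registers with values that depend on their direction, which spreads them over many dense edges. Small counters force any nearly shortest path to load the same values most of the time.

Several ingredients are borrowed. Edge subdivision is from~\cite{AB}. The dense part of the graph is a convex lattice construction as in~\cite{Hesse,CE,HP}, here with the vectors $(v,v^2)$ that are also used in~\cite{BHVWX}. That dense pieces should have few entry points is a main theme of~\cite{BHVWX}. Overlapping critical paths, which choose each edge by comparing their direction with a layer-dependent threshold, come from Bodwin and Hoppenworth's lower bounds for hopsets and shortcut sets~\cite{BH23}.

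\paragraph{Organization.}
Section~\ref{sect:tools} collects three lemmas on layered graphs. Section~\ref{sect:spanner} gives the construction and proves the lower bound. Section~\ref{sect:conclusion} discusses what remains open.

\section{Layered Graphs and Programs}\label{sect:tools}

Fix a finite set of coordinates and a finite set of \emph{directions}. Each direction $\theta$ has a real \emph{price vector} $\eta^\theta$, with one entry per coordinate.

\begin{definition}
An \emph{instruction} is a finite set of vectors called \emph{moves}, together with a positive integer length $\ell(u)$ for each move $u$ and a \emph{designated} move $u^\theta$ for each direction $\theta$. The \emph{slack} of $u$ for $\theta$ is
\[
\sigma^\theta(u)=\ell(u)-\ell(u^\theta)-\langle\eta^\theta,u-u^\theta\rangle.
\]
The instruction has \emph{gap} $\gamma\ge0$ if all its lengths are at least $\gamma$ and $\gamma\le\sigma^\theta(u)\le\ell(u)$ for all $\theta$ and all $u\ne u^\theta$. A \emph{program} is a sequence of instructions, each having a gap.
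\end{definition}

A \emph{graph of the program} is an undirected layered graph in which every vertex carries a vector, its \emph{position}. Every edge joins some layer $i-1$ to layer $i$, changes the position by a move $u$ of the $i$th instruction, and has length $\ell(u)$. Different vertices may have the same position. A \emph{$\theta$-path} runs forward from the first layer to the last using only the moves designated for $\theta$.

\begin{lemma}\label{lem:excess}
Let $\pi$ be a $\theta$-path and $W$ a walk with the same endpoints. One can assign an \emph{excess} $\ex(I)\ge0$ to each instruction $I$ so that $\ell(W)-\ell(\pi)=\sum_I\ex(I)$ and the following holds. If $\ex(I)$ is less than the gap of $I$, then $W$ \emph{obeys} $I$, meaning that it crosses $I$ exactly once, by the move designated for $\theta$.
\end{lemma}

\begin{proof}
Let $\pi_i$ be the position of $\pi$ in layer $i$, and let $\ell_i$ be the length of $\pi$ up to that layer. Give a vertex in layer $i$ with position $x$ the potential $\ell_i+\langle\eta^\theta,x-\pi_i\rangle$. A forward step by move $u$ raises the potential by $\ell(u)-\sigma^\theta(u)\ge0$.

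Charge each step of $W$ its length minus the increase in potential, and let $\ex(I)$ be the total charge within $I$. The charges sum to $\ell(W)-\ell(\pi)$. A forward step is charged $\sigma^\theta(u)\ge 0$, and a backward step is charged at least $\ell(u)$. Thus every step other than a designated forward step is charged at least the gap.
\end{proof}

Most of our instructions get their lengths from the next lemma.

\begin{lemma}\label{lem:lengths}
Let $u_0,\dots,u_k$ be moves, with $u_{i(\theta)}$ designated for $\theta$. Let $0\le\gamma\le Y$ be integers, with $Y\ge1$. Suppose that each $f_i(\theta)=\langle\eta^\theta,u_i-u_{i-1}\rangle$ is an integer in $[0,Y]$, and that
\[
f_i(\theta')\ge f_i(\theta)+2\gamma\qquad\text{whenever } i(\theta)<i\le i(\theta').
\]
Then there are lengths of size $O((k+1)Y)$ that give the instruction gap $\gamma$.
\end{lemma}

\begin{proof}
By hypothesis there is an integer $\tau_i\in[-Y,2Y]$ such that $\tau_i\ge f_i(\theta)+\gamma$ when $i(\theta)<i$, and $\tau_i\le f_i(\theta)-\gamma$ when $i(\theta)\ge i$. Put $\ell(u_i)=3(k+1)Y+\tau_1+\dots+\tau_i$. Every length is at least $(2k+3)Y$. The slack of $u_i$ is
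\[
\sum_{i(\theta)<h\le i}\bigl(\tau_h-f_h(\theta)\bigr)\quad\text{if } i>i(\theta),\qquad\qquad
\sum_{i<h\le i(\theta)}\bigl(f_h(\theta)-\tau_h\bigr)\quad\text{if } i<i(\theta),
\]
and each term of these sums lies in $[\gamma,2Y]$.
\end{proof}

We round real rates to integer moves using the van der Corput sequence. If $t=\sum_i t_i2^i$ in binary, let $\lambda(t)=\sum_i t_i2^{-i-1}\in[0,1)$.

\begin{lemma}\label{lem:round}
Let $\rho$ be real, let $m$ be a power of two, and let $t_0\ge0$ be a multiple of $m$. Then $\sum_{t=t_0}^{t_0+m-1}\floor{\rho+\lambda(t)}$ is either $\floor{m\rho}$ or $\floor{m\rho}+1$, and it equals $m\rho$ when $m\rho$ is an integer. Moreover, $\sum_{t<T}\floor{\rho+\lambda(t)}=T\rho\pm O(\log(T+1))$ for every $T$.
\end{lemma}

\begin{proof}
The $m$ values of $\lambda$ are $\lambda_0+i/m$ for $0\le i<m$, where $\lambda_0\in[0,1/m)$. By Hermite's identity the sum is $\floor{m\rho+m\lambda_0}$. For the last claim, split $[0,T)$ into dyadic intervals.
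\end{proof}

\section{Lower Bounds on Additive Spanners}\label{sect:spanner}

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a $\delta>0$ such that the following holds for all sufficiently large $n$. There is an undirected unweighted $n$-vertex graph on which every spanner with at most $n^{1+\delta}$ edges has additive stretch at least $+n^{73/269-\epsilon}$.
\end{theorem}

The proof occupies this section. The exponents used in the construction are listed in a \emph{schedule}. We build and analyze a graph for an arbitrary schedule, and choose the schedule at the end.

\subsection{Schedules}

A schedule consists of positive integers $L,g$ and two finite sequences of \emph{registers}, called the \emph{stacks} $A$ and $B$. The registers of each stack are numbered $0,1,\dots$, and $j\pm1$ always refers to the stack containing $j$. Let $J$ be the total number of registers. Register $j$ has four nonnegative integer parameters: its \emph{level} $a_j$, \emph{period} $b_j$, \emph{deadline} $d_j$, and \emph{weight} $y_j$.

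Informally, for a large integer $K$, the program runs for $K^L$ ticks. Register $j$ is updated every $K^{a_j}$ ticks along edges of length roughly $K^{y_j-a_j}$. Its updates repeat after $K^{b_j}$ ticks, and it is cleared every $K^{d_j}$ ticks. The stretch we force is roughly $K^{L-g}$.

Register $0$ of $A$ is the \emph{base} register, and we write $d_*$ for its deadline. Every other register is \emph{temporary} if $d_j<L$ and \emph{permanent} if $d_j=L$. Counting over both stacks, let
\[
R(w)=\#\{\text{temporary } j: d_j\le w\},\qquad
F(w)=\#\{j: a_j\le w-2\text{ and } b_j\ge w\}.
\]
A schedule must satisfy five conditions.
\begin{itemize}
\item[(S1)] In each stack, $a_1=a_0+1$, $a_{j+1}-a_j\in\{0,1\}$, and the last register has level $L$. Also $b_0\ge a_0$, $b_{j+1}\ge b_j+1$, and $y_{j+1}\ge y_j+2$. The base register has $a_0=y_0=0$ and $b_0=4$.
\item[(S2)] Deadlines are nondecreasing along each stack, and $\min\{L,b_j+2\}\le d_j\le L$. All deadlines are at least $d_*$, and $d_*\le\min\{L-1,g-8\}$.
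\item[(S3)] $y_j-b_j+8\ge\max\{0,d_j-g\}$ for every $j$.
\item[(S4)] $y_j\le 2a_j+R(a_j)$ for every $j$.
\item[(S5)] $F(w)\ge R(w)+27$ whenever $d_*\le w<L$.
\end{itemize}
Condition (S3) will make deviations expensive, (S4) will bound the total length of the long edges, and (S5) will supply enough information to reload the cleared registers. Note that $b_j\ge a_j$ for all $j$, and that the last register of each stack is permanent.

\subsection{The Construction}

Fix a schedule and let $K$ be a sufficiently large power of two. Until Section~\ref{subsect:choose}, hidden constants may depend on the schedule, and $\tilde O$ also hides powers of $\log K$.

The coordinates are one number $x_j$ for each register and one extra integer $z$. The coordinate of the base register, written $x_*$, is a multiple of $K^{-12}$. All the others are integers.

\paragraph{Directions.}
Let $D=\{0,4,8,\dots\}\cap[0,K/2^J)$, so $|D|=\Theta(K)$. A direction $\theta$ assigns a value in $D$ to each of a number of \emph{variables}. We introduce the variables while defining numbers $\alpha_j,\beta_j,\rho_j$, written in base $K$, along each stack.

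Start with $\alpha_0=0$ and $q_0=0$. Suppose that $\alpha_j\in[0,1)$ has $q_j$ fractional places, where $q_j\le p_j:=b_j-a_j$. Let $v_j$ be a new variable if $j$ has a successor with $a_{j+1}=a_j$, and let $v_j=0$ otherwise. Let $\nu_j$ be the number with a new variable in each of the fractional places $q_j+1,\dots,p_j$ and zeros elsewhere. Define
\begin{equation}\label{eq:rates}
\beta_j=v_j+\alpha_j+\nu_j,\qquad
\rho_j=v_j+\alpha_j+\beta_j,\qquad
\alpha_{j+1}=K^{a_{j+1}-a_j-1}\rho_j.
\end{equation}
The last definition is omitted for the last register.

The number $\rho_j$ arises from $\beta_j$ by doubling some digits. A variable is doubled at most $J$ times, so no digit overflows. Hence $\alpha_{j+1}\in[0,1)$, and it has $q_{j+1}=b_j+1-a_{j+1}\le p_{j+1}$ fractional places. Each of these places holds a different variable, multiplied by a fixed power of two. Furthermore, $\alpha_{j+1}$ and $\beta_j$ induce the same order on directions, including ties.

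\paragraph{Prices.}
The price of $z$ is $-K^{-8}$. Put
\[
U_j=2^{j+1}K^{8+y_j-a_j},\qquad \gamma_j=\tfrac12U_jK^{-p_j}=2^jK^{8+y_j-b_j}.
\]
The price of $x_j$ is $\eta_j=K\eta_{j-1}+U_j\beta_j$, where $\eta_{-1}=0$ in each stack. By (S3), the numbers $\gamma_j$ and $\eta_j$ are integers, and
\begin{equation}\label{eq:gap}
\gamma_j\ge K^{d_j-g}.
\end{equation}

\begin{lemma}\label{lem:prices}
We have $0\le K\eta_{j-1}\le U_j$ and $0\le\eta_j\le2KU_j$. The price $\eta_j$ is determined by $\beta_j$. If $\beta_j^\theta<\beta_j^{\theta'}$ then $\eta_j^{\theta'}\ge\eta_j^\theta+2\gamma_j$.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $e=1$ if $v_j$ is a variable and $e=0$ otherwise. Since $\beta_j<K^e$, we get $\eta_j\le2K^eU_j$. If $j$ has a successor, then (S1) gives $U_{j+1}\ge2K^{1+e}U_j\ge K\eta_j$.

The number $\beta_j$ determines $\alpha_j$, hence $\beta_{j-1}$, hence $\eta_{j-1}$. It therefore determines $\eta_j$.

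Suppose that $\beta_j^\theta<\beta_j^{\theta'}$. If the two directions agree on $v_j$, then $\alpha_j^\theta\le\alpha_j^{\theta'}$, so $\eta_{j-1}^\theta\le\eta_{j-1}^{\theta'}$. The prices $\eta_j$ then differ by at least $U_jK^{-p_j}=2\gamma_j$. Otherwise $\beta_j^{\theta'}-\beta_j^\theta\ge3$, and the prices differ by at least $3U_j-U_j\ge2\gamma_j$.
\end{proof}

\paragraph{Slots.}
Each temporary register owns one \emph{slot}, which has the deadline of that register. The pair $(x_*,z)$ owns $21$ further slots, with deadline $d_*$. Number the slots $1,\dots,S$. We will fill each slot from a variable that can be verified before the slot's deadline.

Call a variable \emph{$w$-readable} if, for some register $j\ge1$ with $d_j\ge w$, it occupies a fractional place $q$ of $\alpha_j$ with $a_j+q\le w-1$.

\begin{lemma}\label{lem:assign}
One can assign distinct variables to the slots so that a slot with deadline $w$ receives a $w$-readable variable, and none of the four variables of the base register is used.
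\end{lemma}

\begin{proof}
Fix $w$ with $d_*\le w<L$. In one stack, the registers counted by $F(w)$ form an interval $j_0,\dots,j_1$. Suppose that it is nonempty. Then $a_{j_1+1}=w-1$, and by (S2) all registers from $j_0$ onward have deadline at least $w$.

Since $b_{j_0}\ge w$, the number $\alpha_{j_0+1}$ has at least $w-1-a_{j_0+1}$ places. The variables in its first $w-1-a_{j_0+1}$ places are $w$-readable. So is $v_j$ for every $j$ with $j_0<j\le j_1$ and $a_{j+1}=a_j$, because it occupies the first place of $\alpha_{j+1}$. There are $(j_1-j_0)-(w-1-a_{j_0+1})$ such indices $j$. This gives $j_1-j_0$ distinct $w$-readable variables in the stack.

The two stacks thus contain at least $F(w)-2$ such variables. After we discard the four base variables, (S5) leaves at least $R(w)+21$. This is the number of slots with deadline at most $w$, so we can assign variables greedily in order of deadline.
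\end{proof}

Fix such an assignment, together with a witness $(j,q)$ of readability for each slot. Let $h_1,\dots,h_S$ be functions from $D$ to $\{0,\dots,K-1\}$, to be chosen in Lemma~\ref{lem:spread}. The \emph{value} of slot $i$ for a direction $\theta$ is $h_i$ applied to the variable of that slot.

\paragraph{The Program.}
The program consists of \emph{ticks} $t=1,\dots,K^L$. Tick $t$ begins with $K^8$ repetitions of a \emph{dense} instruction followed by a \emph{wrap} instruction; these have level $0$. Then come the non-base registers $j$ for which $K^{a_j}$ divides $t$, in a fixed order of nondecreasing level. Each performs a \emph{carry} instruction and a \emph{drive} instruction, both of level $a_j$. The first register of $B$ performs only the drive instruction.

For $0\le w\le L$, cut the ticks into consecutive runs of $K^w$. The instructions of level at most $w$ in one run are contiguous, and we call them a \emph{$w$-block}. For $w\ge1$, a $w$-block consists of $K$ consecutive $(w-1)$-blocks, its \emph{sub-blocks} $1,\dots,K$, followed by instructions of level $w$.

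The instructions are as follows. In the carry and drive instructions of register $j$ at tick $t$, we write $\lambda$ for $\lambda(t/K^{a_j}-1)$.
\begin{description}
\item[Dense.] For each integer $0\le v<K^4$, a move of length $1$ adds $vK^{-12}$ to $x_*$ and $v^2$ to $z$. The designated move has $v=v^\theta:=K^4\beta_0$, where $\beta_0$ belongs to the base register.
\item[Wrap.] One move does nothing and has length $1$. The other subtracts $K^8$ from $z$ and has length $2$. The designated move is the one that keeps $z$ in $[0,K^8)$ along the critical paths defined below. This depends only on $\theta$.
\item[Carry.] The move $(v,c)$ subtracts $Kc$ from $x_{j-1}$ and adds $v+c$ to $x_j$. Here $c\in\{0,1\}$, and $v$ ranges over $D$ if $v_j$ is a variable and is $0$ otherwise. The designated move is $(v_j,\floor{\alpha_j+\lambda})$.
\item[Drive.] A move adds an integer in $\{-1,\dots,K\}$ to $x_j$. The designated move adds $\floor{\beta_j+\zeta+\lambda}$, where $\zeta=0$ except in the case described next.
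\end{description}

Let $j$ be a temporary register whose slot has value $r$. In each $d_j$-block, the drive instructions of $j$ in the first $K$ and the last $K$ of its $b_j$-blocks are called \emph{adjusting}. We set $\zeta=K^{-p_j}$ in the first $r$ of these $b_j$-blocks and $\zeta=-K^{-p_j}$ in the last $r$. Since $d_j\ge b_j+2$, the adjusting instructions lie in sub-blocks $1$ and $K$ of the $d_j$-block.

\begin{lemma}\label{lem:gaps}
Dense instructions have gap $K^{-8}$ and wrap instructions have gap $0$. The carry and drive instructions of register $j$ have $O(K)$ moves. They can be given lengths $O(K^2U_j)$ so that the adjusting ones have gap $0$ and all others have gap $\gamma_j$.
\end{lemma}

\begin{proof}
The price of $x_*$ is $2K^4v^\theta$. So the slack of the dense move $v$ is $(v-v^\theta)^2/K^8$, which lies in $[K^{-8},1]$ when $v\ne v^\theta$. Both wrap moves have slack $0$. For the remaining instructions we apply Lemma~\ref{lem:lengths} with $Y=7KU_j$.

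Order the drive moves increasingly. The difference between consecutive moves has price $\eta_j$. Suppose that the designated move of $\theta$ precedes that of $\theta'$. In a non-adjusting instruction this implies $\beta_j^\theta<\beta_j^{\theta'}$. In an adjusting instruction it implies $\beta_j^\theta<\beta_j^{\theta'}+K^{-p_j}$, and hence $\beta_j^\theta\le\beta_j^{\theta'}$. Lemma~\ref{lem:prices} gives the hypothesis of Lemma~\ref{lem:lengths}, with $\gamma=\gamma_j$ in the first case and $\gamma=0$ in the second.

Order the carry moves $(v,c)$ lexicographically. If the designated move of $\theta$ precedes that of $\theta'$, then again $\beta_j^\theta<\beta_j^{\theta'}$. The step from $(v,0)$ to $(v,1)$ has price $\eta_j-K\eta_{j-1}=U_j\beta_j$, which is larger for $\theta'$ by at least $2\gamma_j$. The step from $(v,1)$ to $(v+4,0)$ has price $3U_j\beta_j+4K\eta_{j-1}$. If this step separates the two designated moves, then $\beta_j^{\theta'}-\beta_j^\theta\ge3$. Its price is then larger for $\theta'$ by at least $9U_j-4U_j\ge2\gamma_j$.
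\end{proof}

\paragraph{Counters.}
Each slot $i$ has a \emph{counter} modulo $K$, which is normally zero. Let the slot have deadline $w$ and witness $(j,q)$. Sub-block $i+2$ of a $w$-block contains at least $K^q$ carry instructions of register $j$, because $a_j+q\le w-1$. During the first $K^q$ of them, the counter adds up the bits $c$ of the moves taken. It keeps the total through the last layer of the sub-block, which we call a \emph{check layer} for slot $i$. The next instruction resets it to zero.

\paragraph{Critical Paths.}
To specify a critical path, choose a direction $\theta$ and an initial value in $\{0,\dots,K-1\}$ for each permanent register. Temporary registers and counters start at zero. The initial values $x_*\in[0,K)$ and $z\in[0,K^8)$ have $13$ and $8$ base-$K$ digits respectively, and these digits are the values of their $21$ slots. The path then makes the moves designated for $\theta$.

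\paragraph{Vertices and Edges.}
A vertex is a triple consisting of a layer, a position, and a list of counter values. Let $G_0$ consist of exactly those vertices and edges that lie on some critical path. It is a graph of the program, and every edge of it respects the rules for the counters. We obtain $G$ by subdividing each edge of length $\ell$ into $\ell$ unit edges. The edges of the dense instructions, which we call \emph{dense edges}, are not subdivided.

\begin{lemma}\label{lem:positions}
Every critical path has the following properties.
\begin{enumerate}
\item Every register has absolute value $O(K\log K)$ throughout, and $0\le z<2K^8$.
\item A temporary register $j$ is zero during every instruction of level at least $d_j$. It equals its slot value at the end of sub-blocks $1,\dots,K-1$ of each $d_j$-block. Within sub-blocks $2,\dots,K-1$, it equals its slot value plus a quantity that depends only on $\theta$ and the layer, and not on $h_1,\dots,h_S$.
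\item The coordinates $x_*$ and $z$ have their initial values at the end of every sub-block of a $d_*$-block.
\end{enumerate}
\end{lemma}

\begin{proof}
First ignore $\zeta$. Before rounding, register $j$ receives $\rho_j$ every $K^{a_j}$ ticks. This includes the base register, which receives $\beta_0=\rho_0$ per tick. If $j$ has a successor, it loses $K\alpha_{j+1}$ every $K^{a_{j+1}}$ ticks. These two rates are equal by~\eqref{eq:rates}. By Lemma~\ref{lem:round}, $x_j$ therefore stays within $O(K\log K)$ of its initial value. The last register of a stack is updated in only one tick.

If $j$ has a successor, then its net change over a $w$-block with $w\ge b_j+1$ is exactly zero. Indeed, the numbers $K^{w-a_j}\alpha_j$, $K^{w-a_j}\beta_j$, and $K^{w-a_{j+1}}\alpha_{j+1}$ are integers, so Lemma~\ref{lem:round} leaves no rounding error.

Now consider $\zeta$. A $b_j$-block contains $K^{p_j}$ drive instructions of $j$. By Lemma~\ref{lem:round}, setting $\zeta=\pm K^{-p_j}$ changes their sum by exactly $\pm1$, and no term changes in the opposite direction. So a temporary register gains its slot value in the first sub-block of each $d_j$-block and loses it in the last. The instructions that change $x_j$ have level at most $a_j+1<d_j$. This proves the claims about all registers, including $x_*$.

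Finally, a dense move adds less than $K^8$ to $z$, and the dense moves of one tick add a multiple of $K^8$.
\end{proof}

In a check layer for slot $i$, the slot can therefore be read from the position of a vertex: it is a temporary register, or a digit of $x_*$ or $z$.

\begin{lemma}\label{lem:check}
If two vertices of a check layer for slot $i$ have the same value of counter $i$, then their positions agree in slot $i$.
\end{lemma}

\begin{proof}
Both vertices lie on critical paths. Let $(j,q)$ be the witness of the slot. By Lemma~\ref{lem:round}, the counter of a critical path equals $e$ or $e+1$, where $e$ is the digit in fractional place $q$ of $\alpha_j$. Since $e$ is even, the counter determines $e$. It thus determines the variable of the slot, and hence the value of the slot. By Lemma~\ref{lem:positions}, this is the value shown by the position.
\end{proof}

\subsection{Size and Stretch}

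\begin{lemma}\label{lem:size}
For every choice of $h_1,\dots,h_S$, the graph $G$ has $\tilde O(K^{L+J+31})$ vertices.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:positions}, a layer has $\tilde O(K^{J-1}\cdot K^{13}\cdot K^8)=\tilde O(K^{J+20})$ positions. The layers on either side of an instruction of level $a$ have only $\tilde O(K^{J+20-R(a)})$ positions.

Attribute each layer after the first to the tick of the preceding instruction. Let $\kappa(t)$ be the number of counters that can be nonzero in tick $t$. For each $w$, at most one counter with deadline $w$ can be nonzero, and only if digit $w-1$ of $t-1$ in base $K$ lies in $\{2,\dots,S+1\}$. If $t$ is a random multiple of $K^a$, then the lowest $a$ digits of $t-1$ equal $K-1$, and the others are independent and uniform. The average of $K^{\kappa(t)}$ over these ticks is therefore at most $(1+S)^L=O(1)$. So the counters change the following totals by only a constant factor.

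The $2K^{L+8}$ dense and wrap instructions contribute $\tilde O(K^{L+J+28})$ vertices. Register $j$ has at most $2K^{L-a_j}$ carry and drive instructions. Each has $O(K)$ moves, of length $O(K^{10+y_j-a_j})$. After subdivision they contribute
\[
\tilde O\bigl(K^{L-a_j}\cdot K^{J+20-R(a_j)}\cdot K\cdot K^{10+y_j-a_j}\bigr)
=\tilde O\bigl(K^{L+J+31+y_j-2a_j-R(a_j)}\bigr)
\]
vertices. The lemma follows from (S4).
\end{proof}

Call a tick \emph{regular} if, for every $1\le w\le L$, its dense instructions lie in one of the sub-blocks $S+4,\dots,K-2$ of their $w$-block. All but an $O(1/K)$ fraction of the ticks are regular. All counters are zero at both ends of a dense edge in a regular tick.

\begin{lemma}\label{lem:force}
Let $H$ be a spanner of $G$ with additive stretch at most $+K^{L-g-1}$, and let $\pi$ be a critical path. There are at least $K^L/2$ regular ticks in which $H$ contains every dense edge of $\pi$.
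\end{lemma}

\begin{proof}
A shortest path in $H$ between the endpoints of $\pi$ corresponds to a walk $W$ in $G_0$ with $\ell(W)-\ell(\pi)\le K^{L-g-1}$. Apply Lemma~\ref{lem:excess}. Call a $w$-block \emph{bad} if its total excess is at least $K^{w-g}$. For each $w$, at most a $1/K$ fraction of the $w$-blocks are bad. Hence at least $K^L/2$ ticks are regular and have their dense instructions in no bad block. Fix a dense instruction $I$ in such a tick. We show that $W$ and $\pi$ use the same edge of $I$.

For a coordinate $x$ and a vertex of $W$, the \emph{error} in $x$ is the value of $x$ at that vertex minus its value on $\pi$ in the same layer. The error is unchanged by an instruction that does not affect $x$, and by an instruction that $W$ obeys. The instructions that affect a non-base register $j$ are its own carry and drive instructions and the carry instructions of $j+1$. By Lemma~\ref{lem:gaps}, \eqref{eq:gap}, and (S2), all of these have gap at least $K^{d_j-g}$, except for the adjusting ones.

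\emph{Permanent registers.} Every instruction that affects a permanent register has gap at least $K^{L-g}$, so $W$ obeys it. The error in such a register is zero throughout.

\emph{Counters.} Let slot $i$ have deadline $w$ and witness $(j,q)$, and consider the $w$-block containing $I$. This block is not bad, and $d_j\ge w$. So $W$ obeys all the carry instructions that counter $i$ records in it. When $W$ first reaches the check layer, its counter therefore equals that of $\pi$. By Lemma~\ref{lem:check}, $W$ and $\pi$ agree in slot $i$ at that moment.

\emph{Temporary registers.} Let $j$ be temporary, and consider the $d_j$-block containing $I$. In sub-blocks $2,\dots,K-1$, the walk $W$ obeys every instruction that affects $x_j$. Pick one such instruction in sub-block $2$ and one in sub-block $K-1$. Each is crossed exactly once. So the visits of $W$ to the layers between them form a single subwalk, and the error in $x_j$ is constant along it. These layers include the check layer, where the error is zero, and the layers of $I$.

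\emph{The base register and $z$.} Consider the $d_*$-block containing $I$. Its excess is less than $K^{d_*-g}\le K^{-8}$. So $W$ obeys all its dense instructions, including $I$, and all its carry instructions. As in the previous case, the error in $x_*$ is constant over sub-blocks $3,\dots,K-2$, and so is the error in $z$ modulo $K^8$. In the $21$ check layers of these coordinates, and in the layer before $I$, every vertex has $z\in[0,K^8)$. The path $\pi$ has the same pair $(x_*,z)$ in all $21$ check layers, so the same is true of $W$. The $21$ checks show that these two pairs agree in every digit. Both errors are therefore zero in the layer before $I$.

Thus $W$ crosses $I$ from the same position as $\pi$, with all counters zero, and by the same move. It uses the same edge.
\end{proof}

It remains to show that the critical paths are spread over many dense edges. Let $E^\circ$ be the set of dense edges in regular ticks. For $e\in E^\circ$, let $\mu(e)$ be the probability that a critical path uses $e$, when its direction and its initial permanent registers are chosen uniformly at random.

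\begin{lemma}\label{lem:spread}
There is a choice of $h_1,\dots,h_S$ for which $\sum_{e\in E^\circ}\mu(e)^2=O(K^{L+8}\cdot K^{-J-24})$.
\end{lemma}

\begin{proof}
Choose all values of all the $h_i$ independently and uniformly. Fix a dense instruction in a regular tick, and take two independent random critical paths with directions $\theta$ and $\theta'$. There are at most $K^{L+8}$ such instructions. So it suffices to show that the two paths use the same edge of this one with probability $O(K^{-J-24})$.

To make the same move, the paths must agree on the four base variables. This has probability $|D|^{-4}$.

Condition on $\theta$, on $\theta'$, and on the slot values of $\theta$. Just before the instruction, each temporary register equals its slot value plus a quantity determined by the direction, by Lemma~\ref{lem:positions}. Likewise, $x_*$ and $z\bmod K^8$ differ from their initial values by quantities determined by the direction. So at most one list of slot values for $\theta'$ makes these coordinates agree on the two paths. Each slot whose variable differs between $\theta$ and $\theta'$ takes its required value with probability $1/K$, independently of the others.

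Whatever the directions and the $h_i$ are, each permanent register agrees with probability at most $1/K$, independently, because its initial value is uniform. There are $J+20-S$ permanent registers. The slot variables are distinct from each other and from the base variables. The probability in question is therefore at most
\[
|D|^{-4}\Bigl(\frac1{|D|}+\frac1K\Bigr)^{S}K^{-(J+20-S)}=O(K^{-J-24}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:edges}
For this choice of $h_1,\dots,h_S$, every spanner $H$ of $G$ with additive stretch at most $+K^{L-g-1}$ has $\Omega(K^{L+J+32})$ edges.
\end{lemma}

\begin{proof}
Average Lemma~\ref{lem:force} over the critical paths, and apply the Cauchy--Schwarz inequality and Lemma~\ref{lem:spread}:
\[
\Bigl(\frac{K^{L+8}}2\Bigr)^2\le\Bigl(\sum_{e\in E^\circ\cap E(H)}\mu(e)\Bigr)^2\le|E(H)|\cdot O(K^{L+8}\cdot K^{-J-24}).\qedhere
\]
\end{proof}

\subsection{Choosing the Schedule}\label{subsect:choose}

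By Lemmas~\ref{lem:size} and~\ref{lem:edges}, a schedule yields a stretch exponent of roughly $(L-g)/(L+J)$.

\begin{lemma}\label{lem:schedule}
For every sufficiently large integer $N$ there is a schedule with $L=303N$, $J=504N+2$, and $g=84N+O(1)$, where the $O(1)$ term is an absolute constant.
\end{lemma}

\begin{proof}
We give a continuous solution and then round it. For each stack, define functions $\hat a,\hat b,\hat y$ of $p$ by linear interpolation in Table~\ref{tab:schedule}.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|rrrrrrrrrrr|rrr}
&\multicolumn{11}{c|}{\bf Stack $A$}&\multicolumn{3}{c}{\bf Stack $B$}\\\hline\hline
$p$&0&42&56&84&112&168&180&228&276&294&348&0&48&156\\\hline
$\hat a$&0&42&56&84&112&147&159&195&231&249&303&147&195&303\\
$\hat b$&0&84&112&147&175&231&249&303&351&369&423&159&303&411\\
$\hat y$&0&84&140&210&266&378&414&522&618&654&762&378&522&738\\\hline
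$2\hat a+Q_A(\hat a)$&0&105&140&210&280&378&414&522&630&678&834&378&522&834\\\hline\hline
\end{tabular}
\caption{\label{tab:schedule}The continuous schedule.}
\end{table}

In both stacks, $\hat a$ has slopes in $[5/8,1]$, $\hat b$ has slopes at least $1$, and $\hat y$ has slopes at least $2$. In stack $A$ the slopes of $\hat b$ are at most $2$. Let $P_A,P_B$ be the inverses of the two functions $\hat a$, and let $Q_A,Q_B$ be the inverses of the two functions $\hat b$. Extend all four by zero to the left. They are Lipschitz, and $Q_A$ has slopes in $[1/2,1]$ on $[0,303]$. We need three facts.

\begin{enumerate}
\item[(i)] In stack $A$ we have $\hat y\ge2\hat b-84$, and in stack $B$ we have $\hat y\ge\hat b+219$. This holds in every column of the table, and hence everywhere.

\item[(ii)] In both stacks, $\hat y\le2\hat a+Q_A(\hat a)$. The breakpoints of $Q_A$ in $(0,303)$ are $112$, $147$, $231$, and $249$. So both sides are linear between consecutive columns, except in the last interval of $B$, and the table gives the inequality. In that last interval the left side has slope $2$ and the right side has slope at least $2$.

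\item[(iii)] On $[0,303]$ we have $P_A+P_B-Q_A-Q_B\ge Q_A$. All four functions are linear between the columns below, where the inequality holds.
\[
\begin{array}{l|rrrrrrr}
w&0&112&147&159&231&249&303\\\hline
P_A&0&112&168&180&276&294&348\\
P_B&0&0&0&12&84&102&156\\
Q_A&0&56&84&96&168&180&228\\
Q_B&0&0&0&0&24&30&48\\\hline
P_A+P_B-Q_A-Q_B&0&56&84&96&168&186&228
\end{array}
\]
\end{enumerate}

Let $L=303N$. Give stack $A$ the registers $0,\dots,348N$ and stack $B$ the registers $0,\dots,156N$. In both stacks put
\[
a_j=\floor{N\hat a(j/N)},\qquad b_j=\floor{N\hat b(j/N)}+4.
\]
With absolute integer constants $M,M'$ to be chosen below, put
\begin{align*}
d_j&=\min\{L,b_j+M\},& y_j&=\max\{2j,\floor{N\hat y(j/N)}-M'\}&&\text{in } A,\\
d_j&=L,& y_j&=\floor{N\hat y(j/N)}-M'&&\text{in } B.
\end{align*}
Condition (S1) follows from the table and the bounds on the slopes.

Since the inverse functions are Lipschitz, there is an integer constant $c$, independent of $N$, $M$, and $M'$, such that for $0\le w\le L$,
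\[
F(w)\ge NQ_A(w/N)-c\qquad\text{and}\qquad
\bigl|R(w)-NQ_A\bigl((w-M)/N\bigr)\bigr|\le c.
\]
The first inequality uses (iii). For $w\ge d_*=M+4$, the second gives $R(w)\le NQ_A(w/N)-M/2+c$. So $M=4c+54$ ensures (S5).

For all $w\le L$ we also have $R(w)\ge NQ_A(w/N)-M-c$. With (ii) this gives
\[
\floor{N\hat y(j/N)}\le2a_j+R(a_j)+M+c+3.
\]
Take $M'=M+c+3$. Then (S4) holds except possibly where $y_j=2j$ in stack $A$. Now $\hat y(p)\ge2p+42$ for $p\ge112$. So for large $N$, the equality $y_j=2j$ requires $j\le112N$. In that range $a_j=j$, and (S4) holds there too.

In stack $A$ we have $b_j\le2j+4\le y_j+4$. In stack $B$, fact (i) gives $y_j\ge b_j$ for large $N$. Fact (i) also gives $y_j-b_j\ge d_j-84N-O(1)$ in both stacks. Hence (S3) holds for some $g=84N+O(1)$. Finally, $d_*$ is a constant, so (S2) holds for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the schedule of Lemma~\ref{lem:schedule} and put $s=L+J+31=807N+33$. As $N$ grows,
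\[
\frac{L-g-1}{s+1/2}=\frac{219N-O(1)}{807N+O(1)}\longrightarrow\frac{73}{269}.
\]
Fix $N$ so that this ratio exceeds $73/269-\epsilon$.

Given a large $n$, let $K$ be the largest power of two with $K^{s+1/2}\le n$, so that $n=\Theta(K^{s+1/2})$. By Lemma~\ref{lem:size}, $G$ has $\tilde O(K^s)\le n$ vertices. Add isolated vertices until it has exactly $n$. With $\delta=1/(4s)$ we have $n^{1+\delta}=o(K^{s+1})$. By Lemma~\ref{lem:edges}, a spanner with at most $n^{1+\delta}$ edges has additive stretch greater than $K^{L-g-1}$. This is at least $n^{73/269-\epsilon}$ for large $n$.
\end{proof}

\section{Conclusion}\label{sect:conclusion}

Theorem~\ref{thm:main} does not determine the optimal stretch of linear-size spanners. Together with~\cite{TZ}, it places the exponent between $0.271$ and $0.403$. We have also not proved that Table~\ref{tab:schedule} is the best solution of (S1)--(S5). Any family of schedules with $L\to\infty$ and a larger limit of $(L-g)/(L+J)$ would improve the theorem with no other change to the proof.

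The argument uses the fact that a spanner is a subgraph. Our graph has only $K^{504N+O(1)}$ critical paths, which is far fewer than $n$, so a linear-size emulator can join the endpoints of each one by a single weighted edge. A bound for emulators would need a different schedule, as well as an analysis of emulator edges that span blocks of every level.

\end{document}
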